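\documentclass[reqno,11pt]{article}
\usepackage[margin=2.5cm,a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\newcommand{\te}{\tilde\eta}
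\newcommand{\tX}{\tilde X}
\title{Ray classes of real quadratic fields and the Bloch group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
Let $K$ be a real quadratic field, and let $\chi$ be a ray class character of $K$ ramified at exactly one real place. Gross's conjecture predicts that $L'(-1,\chi)$ comes from regulators of $K_3$. We prove, for every $K$ and every modulus, that the corresponding partial zeta derivatives have the form $D(\xi)/\pi$, where $D$ is the Bloch--Wigner dilogarithm and $\xi$ lies in the Bloch group of $\overline{\Q}$. This is the analogue at $s=-1$ of the algebraicity of Stark units. The proof constructs a family of $3$-cycles of operators from the modular quantum dilogarithm, and shows that finite-dimensional cycles split off at the real quadratic fixed points of elements of $\Gamma_1(N)$.
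\end{abstract}

\section{Introduction}

Let $K\subset\R$ be a real quadratic field of discriminant $d_K$, and write $\lambda'$ for the conjugate of $\lambda\in K$. For a nonzero ideal $\mathfrak m$, let $\mathrm{Cl}(\mathfrak m\infty_2)$ be the ray class group in which $(\lambda)$ is trivial when $\lambda\equiv^*1\pmod{\mathfrak m}$ and $\lambda'>0$. Let $\mathfrak r$ be the class of those $(\lambda)$ with $\lambda\equiv^*1\pmod{\mathfrak m}$ and $\lambda'<0$. The difference of partial zeta functions
\[
Z(s,\fC)=\zeta(s,\fC)-\zeta(s,\mathfrak r\fC)\qquad(\fC\in\mathrm{Cl}(\mathfrak m\infty_2))
\]
vanishes at $s=0,-1,-2,\dots$, and we are interested in its derivatives there.

Over an imaginary quadratic field, ray classes are labelled by binary quadratic forms modulo $\pm\Gamma_1(N)$, and the values of modular functions at their roots generate the ray class fields (\cite{EKS}). Over $K$ the roots are real, and modular functions have no values at them. Nevertheless, Radchenko and Wheeler have recently proved the algebraicity part of Stark's conjecture.

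\begin{theorem}\label{RW}
The numbers $\exp Z'(0,\fC)$ are algebraic.
\end{theorem}
\begin{proof}
See \cite[Theorem 1 and \S2.3]{RW}.
\end{proof}

At $s=-1$ the logarithm should give way to the dilogarithm
\[
D(z)=\im\mathrm{Li}_2(z)+\arg(1-z)\log|z|.
\]
For a field $k\subseteq\C$, the rational Bloch group $\mathcal B(k)$ consists of the sums $\sum n_i[z_i]$, with $n_i\in\Q$ and $z_i\in k\setminus\{0,1\}$, such that $\sum n_i\,z_i\wedge(1-z_i)=0$ in $\bigwedge^2k^*\otimes\Q$, modulo the five-term relation. When $k\subseteq\overline\Q$, it is $K_3(k)\otimes\Q$, and $D$ is its regulator. Put
\[
\cR=D(\mathcal B(\overline\Q)).
\]
This is a countable $\Q$-subspace of $\R$, and transcendental arguments do not enlarge it.

\begin{proposition}\label{rigid}
We have $D(\mathcal B(\C))=\cR$. The hyperbolic volume class maps $H_3(\mathrm{SL}_2(\C),\Q)$ into $\cR$.
\end{proposition}
\begin{proof}
See \cite[Chapters 8 and 10]{Dupont}.
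\end{proof}

Elliptic curves with complex multiplication supply elements of $\cR$.

\begin{theorem}\label{Deninger}
If $\fC$ is a ray class of an imaginary quadratic field, then $\pi\zeta'(-1,\fC)\in\cR$.
\end{theorem}
\begin{proof}
See \cite{Deninger}, and \cite{Sato} for a Galois-equivariant refinement.
\end{proof}

Gross's conjecture \cite{Gross}, which is Beilinson's conjecture for Artin motives, predicts the same for $Z(s,\fC)$. Apart from critical values, its known cases are derived from Borel's theorem on Dedekind zeta functions and from the abelian extensions of $\Q$ and of imaginary quadratic fields (\cite{Borel}, \cite{Beilinson}, \cite{Deninger}; see \cite[\S3]{Nickel}). These do not reach a general ray class character of $K$. Numerical tests of the conjecture can be found in \cite{BGJ} and, for real quadratic fields, in \cite{VZ}.

Our aim is to prove that
\[
\pi Z'(-1,\fC)\in\cR\qquad\text{for all $K$, $\mathfrak m$ and $\fC$}
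\]
(Theorem \ref{main}). Consequently, $\pi L'(-1,\chi)$ is a linear combination of dilogarithms of algebraic numbers, with coefficients in $\Q(\chi)$, whenever $\chi$ is ramified at exactly one real place. As in Theorem \ref{RW}, the field of definition is left open. We do not prove that the elements come from the ray class field or obey a reciprocity law, both of which the full conjecture requires.

We begin with a matrix $\gamma\in\Gamma_1(N)$ and a real parameter $\tau$. The modular quantum dilogarithm acts on an $L^2$-space $H$ and satisfies the pentagon relation there. We make it act on a second space $\cE$, a first cohomology space of a free group, and prove a pentagon relation on $\cE$ as well (Theorem \ref{pentagon}). From the associahedron we then obtain $3$-cycles on $H$ and on $\cE$ (Proposition \ref{cycle}). When $\gamma\tau-\tau\in\Z$, the space $\cE$ is an extension of $H$ by a finite-dimensional space, so that the volumes of the two cycles differ by an element of $\cR$. For general $\tau$ we compute the derivative of this difference (Theorem \ref{difference}). It is governed by an Eisenstein series of weight $4$, and integrating it gives the zeta values.

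The idea that the pentagon relation has finite-dimensional consequences at real quadratic points is due to \cite{RW}, although we do not use their finite relation. The action on $\cE$ is modelled on Kontsevich's noncommutative cluster transformation (\cite{BR}) and on the quantization in \cite{Goncharov}. Our volume is Hamida's formula for the Borel regulator \cite{Hamida}, applied to almost commuting operators in the spirit of \cite{HH} and \cite{CK}.

\section{The modular quantum dilogarithm}

Write $e(z)=e^{2\pi iz}$. Throughout, we fix an even positive integer $N$, a root of unity $\zeta=e(r/N)\neq1$, and
\[
\gamma=\begin{bmatrix}a&b\\c&d\end{bmatrix}\in\Gamma_1(N)\quad\text{with }c>0 .
\]
Unless otherwise stated, $\tau$ is real and $j=c\tau+d>1$. Put $q=e(\tau)$, $\tilde q=e(\gamma\tau)$ and $Q=q/\tilde q$.

Let $\A=\R\times\Z/c\Z$. For $x=(x_\infty,x_c)$ and $y$ in $\C\times\Z/c\Z$, set
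\[
\pr xy=e(x_\infty y_\infty+dx_cy_c/c).
\]
Limits, derivatives, and real and imaginary parts refer to the first coordinate. An integral over $\A$ is the sum of $c$ Lebesgue integrals. With $\ell=(j-1)/\sqrt{cj}$, define
\[
\eta=(-i\sqrt{j/c},\,1),\quad\te=(-i/\sqrt{cj},\,a),\quad x_0=(-i\ell/2,\,(1-a)/2),\quad\omega=(0,\,rc/N),
\]
and let $\sigma=\eta-\te=2x_0$. Then
\[
\pr\eta\eta=q^{-1},\quad\pr\te\te=\tilde q,\quad\pr\eta\te=1,\quad\pr\sigma\sigma=Q^{-1},\quad\pr\omega\eta=\pr\omega\te=\zeta .
\]
Put $X(x)=-\pr{x-x_0}\eta$ and $\tX(x)=-\pr{x-x_0}\te$. For $|\im x|<(j+1)/(2\sqrt{cj})$ we define
\begin{equation}\label{logA}
\log A(x)=-\frac1c\int_\A\frac{\pr{x-x_0}y\,dy}{y_\infty(1-\pr y\eta^{-1})(1-\pr y\te)},
\end{equation}
where the contours pass below $y_\infty=0$.

Let $H=L^2(\A)$. A function $\phi$ acts on $H$ by multiplication, and $\phi(p)$ denotes the corresponding Fourier multiplier, normalized so that $\pr pyf(x)=f(x+y)$. By a \emph{Hermite function} we mean a function equal to a polynomial times $e^{-\pi x_\infty^2}$ on each component.

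\begin{proposition}\label{basic}
The function $A$ is meromorphic on $\C\times\Z/c\Z$ and has the following properties.
\begin{enumerate}
\item[\textup{(i)}] $A(x-\eta)=(1+X(x))A(x)$ and $A(x)=(1+\tX(x))A(x+\te)$.
\item[\textup{(ii)}] The function $T(x)=A(x)A(-x)$ has modulus one on $\A$, and
\[
T(x+y)T(0)=T(x)T(y)\pr xy^{-1}.
\]
In horizontal strips, $A\to1$ as $x\to-\infty$ and $A/T\to1$ as $x\to+\infty$. The convergence is exponential, at a rate bounded below when $j$ is bounded.
\item[\textup{(iii)}] Put $T_1=T(x)$, $T_2=T(p)$, $B=A(p)$ and $C=T_2^{-1}AT_2$. Then $AB=BCA$ on $H$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $\im\tau>0$, the residues at $y=n\eta$ and $y=n\te$ give $A=(-\tX;\tilde q)_\infty/(-X;q)_\infty$. So $A(x_0+y)^{-1}$, for $y=(iz\sqrt{c/j},0)-m\eta+n\te$, is the function $\Phi_{\gamma,m,n}(z;\tau)$ of Garoufalidis, Kashaev and Zagier. For (i) and (ii) see \cite[\S2.2]{RW}; the rate of convergence comes from moving the contour in (\ref{logA}).

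Part (iii) is the pentagon relation (\cite{FK}, \cite{AK}, \cite{Dimofte}). We match it with the integral form in \cite[\S2.2]{RW}. Let $\varrho=x_0+\te$. That form says that $A(x)^{-1}=\int\varphi(w)\pr xw\,dw$, with $\varphi(w)$ a constant times $\pr\varrho wA(w+\varrho)$, and that
\[
\frac{A(x-y)}{A(x)}=\int\varphi(w)\frac{A(-y-\varrho)}{A(w-y-\varrho)}\pr xw\,dw
\]
for small $0<\im w<\im y$. By (ii), it follows that the coefficient of $\pr py\pr xw$ in both $AB^{-1}A^{-1}$ and $C^{-1}B^{-1}$ is the boundary value of $\varphi(w)\varphi(y-w)T(y)/T(y-w)$.
\end{proof}

Put $A^\natural=A\tX/(1+\tX)$, $B^\natural=A^\natural(p)$ and $C^\natural=T_2^{-1}A^\natural T_2$.

\begin{lemma}\label{shifted}
These operators are bounded, and $A^\natural B^\natural=BC^\natural A$.
\end{lemma}
\begin{proof}
Let $A_y(x)=A(x+y)T(x)/T(x+y)$, $B_y=A_y(p)$ and $C_y=T_2^{-1}A_yT_2$. For $y\in\A$, the Weyl relations give
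\[
A_yB_y=c_y\pr pyAB\pr xy,\qquad C_y=c_y\pr pyC\pr xy,
\]
where $c_y=\pr yy^{-1}T(0)^2/T(y)^2$. Hence $A_yB_y=BC_yA$. By Proposition \ref{basic} (ii), the operators $A_y$ are bounded and strongly continuous on $\im\te\le\im y\le0$, and holomorphic in the interior. So the identity persists at $y=\te$, where $T(x)/T(x+\te)=\tX(x)$ and $A_y=A^\natural$.
\end{proof}

The operator $\Delta=T_1T_2T_1=T_2T_1T_2$ is a constant multiple of the Fourier transform, and $\Delta^{-1}\phi(x)\Delta=\phi(p)$. Let $\chi_1=\pr x\omega$ and $\chi_2=\pr p\omega$. We call the words in $\chi_1,\chi_2$ \emph{translations}, and the words in $T_1,T_2,\chi_1,\chi_2$ \emph{Clifford elements}.

A \emph{step function} is a smooth function on $\A$ whose derivative is a Schwartz function and whose two limits do not depend on the component. Let $\cS$ be the algebra of operators with Schwartz kernel. Let $\cT$ be the algebra generated by $\cS$ and the Clifford conjugates of step functions.

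Each such conjugate is a function of a linear form $n_1x+n_2p$. Along a ray in the $(x,p)$-plane it tends to a constant, unless the form vanishes on that ray. Replace every rational direction on the circle at infinity by a copy of $\A$, called an \emph{edge}. Then every $M\in\cT$ has a \emph{symbol}, which is a function on this circle and is locally constant outside finitely many edges. The \emph{top} and \emph{bottom} edges are $p=\pm\infty$ with $x$ finite, and the \emph{right} and \emph{left} edges are $x=\pm\infty$ with $p$ finite.

\begin{lemma}\label{calculus}
\begin{enumerate}
\item[\textup{(i)}] The symbol map is a homomorphism with kernel $\cS$; in particular, $[\cT,\cT]\subseteq\cS$. The algebra $\cT$ is stable under holomorphic functional calculus, and its elements with invertible symbol are Fredholm.
\item[\textup{(ii)}] Clifford elements and $A$ normalize $\cT$. On the circle, $A$ acts trivially on the left half and as $T_1$ on the right half.
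\item[\textup{(iii)}] Suppose that the symbol of $M$ is $M_+$ on the top edge, $M_-$ on the bottom edge, and zero elsewhere. If $\phi(x)=A(\pm x+y)$ with $y\in\A$, then
\[
\Tr(\phi M\phi^{-1}-M)=-\frac1{2\pi i}\int_\A(M_+-M_-)\,d\log\phi .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) This is the standard Weyl calculus. Functions of transverse linear forms interact only through products of two rapidly decreasing factors. Hence, modulo Schwartz functions, the Weyl symbol of a product of generators is the pointwise product, taken in any order. The remaining assertions follow by inverting symbols, since $\cS M\cS\subseteq\cS$ for every bounded $M$.

(ii) Write $A^{\pm1}=\phi_-+\phi_+T_1^{\pm1}$, where $\phi_-,\phi_+$ are step functions supported on half-lines.

(iii) It suffices to take $M=M_+(x)\psi(p)$, where $\psi$ increases from $0$ to $1$. The kernel of $\psi(p)$ has the singularity $-1/(2\pi i(x-y))$. So the kernel of $\phi M\phi^{-1}-M$ equals $-M_+(\log\phi)'/2\pi i$ on the diagonal.
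\end{proof}

\section{An action on the cohomology of a free group}

In this section we construct the second space on which $A$ and the Clifford elements act. Let
\[
Z_1=X/\tX=\pr{x-x_0}\sigma,\qquad Z_2=\pr{p+x_0}\sigma .
\]
These unbounded operators commute with translations, and
\begin{equation}\label{ZZ}
Z_1Z_2=QZ_2Z_1,\qquad T_1^{-1}Z_2T_1=Z_2Z_1^{-1},\qquad T_2^{-1}Z_1T_2=Z_1Z_2 .
\end{equation}
Let $H_i\subset H$ be the domain of $Z_i$. Thus $H_2$ is the Hardy space of the strip $-\ell<\im x<0$. Let $H_{12}=\{h\in H_2\mid Z_1h\in H_2\}$.

\begin{definition}
Let $\cE$ be the cokernel of
\[
\mathsf d:H_{12}\to H_2\oplus H_1,\qquad h\mapsto((Z_1-1)h,\,(Z_2-1)h).
\]
We write $f=(f_1,f_2)$ both for a pair and for its class. For a pair we put
\[
k(f)=(1-QZ_2)f_1+(Z_1-Q)f_2\in H,\qquad\text{so that}\quad k(\mathsf dh)=(Q-1)h .
\]
\end{definition}

On a compact interval of values of $\tau$, take $w=(1+Z_1^{1/n})^n$ with $n$ so large that $w$ has no zero near the closed strip. We identify $H_1$, $H_2$ and $H_{12}$ with $H$ by means of $w(x)$, $w(p)$ and $w(p)w(x)$, respectively. Under these identifications, multiplication on $H_2$ by a step function $\phi$ holomorphic around the strip belongs to $\cT$. Indeed, for a cutoff $\psi(p)$ going from $0$ to $1$, we have $\phi=(1-\psi)\phi+\psi Z_2^{-1}\phi(x+\sigma)Z_2$.

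\begin{lemma}\label{bundle}
The space $\cE$ is the image of a projection in $M_2(\cT)$, which is real analytic in $\tau$ and has a symbol of rank one.
\end{lemma}
\begin{proof}
Both entries of $\mathsf d$ lie in $\cT$ and are analytic in $\tau$. The symbol of the first is $\pm1$ where $x\to\pm\infty$. That of the second is a nonzero multiple of $w(x)/w(x+\sigma)$ on the top edge, and is $-1$ on the bottom edge. Since $\mathsf d$ is injective, $\mathsf d^*\mathsf d$ is invertible, and we take $1-\mathsf d(\mathsf d^*\mathsf d)^{-1}\mathsf d^*$.
\end{proof}

Let $Y$ be the finite set of zeros of $Z_1-1$ in the strip; it contains $x_0$. We call $\tau$ \emph{regular} if no zero lies on the boundary. This excludes only a discrete set. Put
\[
u_1(f)=f_2-(Z_2-1)\frac{f_1}{Z_1-1},\qquad u_2(f)=f_1-(Z_1-1)\frac{f_2}{Z_2-1}.
\]
Here $u_1$ is computed from the boundary values of the meromorphic function $f_1/(Z_1-1)$, and $u_2$ is computed likewise after Fourier transformation. For regular $\tau$, the map
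\begin{equation}\label{coord}
\cE\to H_1\oplus\C^Y,\qquad f\mapsto(u_1(f),\,f_1|_Y)
\end{equation}
is an isomorphism, because $f_1|_Y=0$ means that $f_1\in(Z_1-1)H_{12}$.

\begin{definition}\label{action}
For $\phi\in\{A,T_1,\chi_1\}$ and regular $\tau$, let $\phi$ act on $\cE$ by multiplying $u_1$ by $\phi$, and $f_1(y)$ by $\phi(y-\sigma)$ for each $y\in Y$. Let $\Pi$ be the projection onto the coordinate $f_1(x_0)$ in (\ref{coord}).
\end{definition}

By Proposition \ref{basic} (i),
\begin{equation}\label{Ashift}
A(x-\sigma)=A(x)\frac{1+X}{1+\tX}=A(x)+A^\natural(x)(Z_1-1).
\end{equation}
Near the strip, $X=\tX=-1$ holds only at $x_0$, where the quotient in (\ref{Ashift}) equals $j$. Hence $\phi(y-\sigma)=\phi(y)$ at the zeros $y$ of $Z_1-1$ near the strip, except when $\phi=A$ and $y=x_0$. These values are finite and nonzero, since $y$ or $y-\sigma$ lies in the region of convergence of (\ref{logA}). We put
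\[
E_0=A(-x_0)=jA(x_0),\qquad t=T(x_0)=E_0^2/j .
\]

\begin{lemma}\label{analytic}
The operators of Definition \ref{action} and the inverses $\phi^{-1}$ extend real analytically to all $\tau$. The operator of $\phi$ lies in $M_2(\cT)\phi$, and $\Pi$ lies in $M_2(\cS)$.
\end{lemma}
\begin{proof}
Locally in $\tau$, choose an analytic family of Hermite functions $P$ with $P(y)=\phi(y-\sigma)$ at the zeros $y$ of $Z_1-1$ near the closed strip. Then $\phi$ is induced by
\[
(f_1,f_2)\mapsto\Big(Pf_1,\ \phi f_2+\frac{P(x+\sigma)-\phi(x)}{Z_1(x+\sigma)-1}Z_2f_1-\frac{P(x)-\phi(x)}{Z_1(x)-1}f_1\Big).
\]
The two quotients remain regular when a zero crosses the boundary, so this formula has the required properties. The same works for $\phi^{-1}$. For $\Pi$, take $\phi=0$ and let $P$ interpolate the characteristic function of $x_0$.
\end{proof}

By (\ref{ZZ}) we have $\Delta^{-1}Z_1\Delta=QZ_2$ and $\Delta^{-1}Z_2\Delta=Z_1^{-1}$. So we may let $\Delta$ act on $\cE$ by
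\[
\Delta(f_1,f_2)=(\Delta Z_1f_2,\,-\Delta f_1),
\]
and then
\begin{equation}\label{Deltau}
u_1(\Delta f)=-\Delta u_2(f),\qquad u_2(\Delta f)=\Delta Z_1u_1(f).
\end{equation}
On $\cE$ we define $B=\Delta^{-1}A\Delta$, $T_2=\Delta^{-1}T_1\Delta$, $\chi_2=\Delta^{-1}\chi_1\Delta$ and $C=T_2^{-1}AT_2$. Each of $B$, $T_2$, $\chi_2$ multiplies $u_2$, and the values of the Fourier transform of $f_2$ on $Y-\sigma$, by its function of $p$.

Translations act componentwise. On pairs of polynomials times decreasing complex Gaussians we have
\[
T_1f=(T_1f_1,\,T_1(f_2-Z_2Z_1^{-1}f_1)),\qquad T_2f=(T_2(f_1+Z_1f_2),\,T_2f_2).
\]
Regard $f$ as a $1$-cocycle on the free group generated by $Z_1$ and $Z_2$. These are then the maps induced by the substitutions (\ref{ZZ}), which satisfy the braid relation. It follows that $T_1T_2T_1=T_2T_1T_2=\Delta$ on $\cE$, and $\Delta^4$ is a scalar. So, on $\cE$ as on $H$, the Clifford elements give a projective representation of $\mathrm{SL}_2(\Z)\ltimes(\Z\omega)^2$.

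A \emph{root} is a triple $\alpha=(n_1,n_2;y)\in\Z^2\oplus\Z\omega$ with $\gcd(n_1,n_2)=1$. Write $\det(\alpha,\beta)$ for the determinant of the first two coordinates, and put
\[
\alpha_1=(1,0;0),\qquad\alpha_2=(0,1;0),\qquad\alpha_3=(1,0;\omega).
\]
We abbreviate $\alpha_1$, $\alpha_1+\alpha_2$, $-\alpha_2-\alpha_3$ to $1$, $12$, $-23$, and so on. Clifford elements act transitively on roots: $T_i\beta=\beta+\det(\alpha_i,\beta)\alpha_i$, while $\chi_1$ and $\chi_2$ add $-n_2\omega$ and $n_1\omega$ to $y$. Up to scalars, the stabilizer of $\alpha_1$ is generated by $T_1$ and $\chi_1$. So for $\alpha=g\alpha_1$ we may define
\[
A_\alpha=gAg^{-1},\qquad T_\alpha=gT_1g^{-1},\qquad\Pi_\alpha=g\Pi g^{-1},\qquad L_\alpha=\Pi_\alpha\cE .
\]
Then $A_2=B$ and $A_{12}=C$. On the line $L_\alpha$, the operators $A_\alpha$ and $T_\alpha$ act by $E_0$ and $t$. The element $R=\Delta^2$ reflects the variable of $u_1$ by (\ref{Deltau}), and acts on $Y$ by $y\mapsto\sigma-y$. Therefore
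\begin{equation}\label{inversion}
\Pi_{-\alpha}=\Pi_\alpha,\qquad T_{-\alpha}=T_\alpha,\qquad A_{-\alpha}A_\alpha=T_\alpha\ \text{ on }\ker\Pi_\alpha .
\end{equation}

We now compare the actions on $\cE$ and $H$, first when $Q=1$ and then in general.

\begin{lemma}\label{RM}
If $Q=1$, then $k$ induces a surjection $\cE\to H$ with finite-dimensional kernel. It commutes with $A$ and with the Clifford elements, and it kills every $L_\alpha$.
\end{lemma}
\begin{proof}
We have $k\circ\mathsf d=0$, and the symbol of $k$ vanishes nowhere. So the induced map is Fredholm. Its image contains the dense space $(Z_1-1)H_1$, and hence it is surjective. The other assertions follow from $k=(Z_1-1)u_1$ and $k(\Delta f)=\Delta k(f)$.
\end{proof}

\begin{proposition}\label{symbol}
Let $\tau$ range over a compact interval. After adding to $\cE$ and $H$ finite-dimensional spaces with trivial action, there is a smooth family of isomorphisms $W:\cE\to H$ with entries in $\cT$ such that every word $g$ in $A,T_i,\chi_i$ satisfies
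\[
WgW^{-1}=\kappa(g)\,g,
\]
where $\kappa(g)\in\cT$ has a symbol of modulus one. Moreover:
\begin{enumerate}
\item[\textup{(i)}] The symbol of $\kappa(g)$ is $1$ if $g$ is a translation, or $g=A_\alpha$ with $n_1,n_2\ge0$.
\item[\textup{(ii)}] Consider the two edges on which $x+p$ is finite. If $(n_1,n_2)=\pm(1,1)$, then $\kappa(A_\alpha)$ and $\kappa(T_\alpha)$ have symbol $1$ on both. The symbol of $\kappa(R)$ is $1$ on one of them and $Q^{\pm1}$ on the other.
\end{enumerate}
\end{proposition}
\begin{proof}
Consider
\begin{align*}
\Theta^+&=(Z_1-Q)u_1=k+\frac{1-Q}{Z_1-1}f_1,\\
\Theta^-&=(Z_1-1)u_1=f_1+(Z_1-1)f_2-Q\frac{Z_1-1}{Z_1-Q}Z_2f_1 .
\end{align*}
As maps $H_2\to H$, the inclusion has symbol zero on the top edge, and $Z_2$ has symbol zero on the bottom edge. Hence, for every $\tau$, $\Theta^+$ trivializes the symbol line of $\cE$ off the bottom edge, and $\Theta^-$ does so off the top edge. They agree where $x\to+\infty$, while $\Theta^+=Q\Theta^-$ where $x\to-\infty$. So they glue to a trivialization $\Theta$ over the universal cover of the circle, which a full turn multiplies by $Q^{\pm1}$.

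Follow the arc from the bottom edge through the right and top edges to the left edge. On it, $\Theta$ is the symbol of
\[
f_1+(Z_1-1)f_2\ \text{(bottom edge)},\qquad k\ \text{(in between)},\qquad Q((1-Z_2)f_1-f_2)\ \text{(left edge)}.
\]
The same three expressions arise from
\begin{equation}\label{ku2}
(1-QZ_2)u_2=k+\frac{1-Q}{Z_2-1}f_2
\end{equation}
off the left edge, and from $Q(1-Z_2)u_2$ on it.

Each generator multiplies $u_1$ or $u_2$ by its function. Therefore $\Theta$ is equivariant, provided that we lift each generator to the universal cover so that it has fixed points. (For irregular $\tau$ use continuity.) The resulting lift of $R=(T_1T_2T_1)^2$ is a half turn.

Let $\varpi$ be a function of modulus one on the universal cover such that $\varpi\Theta$ descends to the circle. We choose it equal to a power of $Q$ between consecutive lifts of the edge in direction $(-1,-1)$. On those lifts we interpolate, in the same way on all $c$ components. Let $W$ have symbol $\varpi\Theta$. It is a family of Fredholm operators over an interval, and so becomes invertible after adding finite-dimensional spaces. The symbol of $\kappa(g)$ is $\varpi/g(\varpi)$, from which (i) and (ii) can be read off.
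\end{proof}

\section{The pentagon relation for mutations}

On $\cE$ the relation $AB=BCA$ fails by an operator of rank one. We shall repair it by adjoining some lines.

\begin{definition}
A \emph{seed} is a finite set $S$ of roots, distinct up to sign. Put
\[
\cE_S=\cE\oplus\bigoplus_{\beta\in S}L_\beta,
\]
an external direct sum whose added lines we call \emph{slots}. A Clifford element $g$ maps $\cE_S$ to $\cE_{gS}$. The \emph{mutation} at $\alpha\in S$ replaces $\alpha$ by $-\alpha$, and replaces $\beta$ by $T_\alpha\beta$ whenever $\det(\alpha,\beta)>0$. The map $\mu_\alpha$ between the corresponding spaces is
\[
(f,y)\mapsto\big(A_\alpha f+y,\ t(1-j)\Pi_\alpha f-E_0y\big)\qquad\text{on }\cE\oplus L_\alpha .
\]
On any other slot $L_\beta$ it is $T_\alpha$, $A_\alpha$ or the identity, according as $\det(\alpha,\beta)$ is positive, zero or negative.
\end{definition}

The square of $\left[\begin{smallmatrix}E_0&1\\t(1-j)&-E_0\end{smallmatrix}\right]$ is the scalar $t$. Together with (\ref{coord}) and (\ref{inversion}), this gives
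\begin{equation}\label{easy}
\mu_{-\alpha}\mu_\alpha=T_\alpha,\qquad\mu_\alpha\mu_\beta=\mu_\beta\mu_\alpha\quad\text{if }\det(\alpha,\beta)=0 .
\end{equation}

\begin{lemma}\label{narrow}
Let $j$ be sufficiently close to $1$, and let $f=(0,f_2)$ with $f_2$ a Hermite function. Then
\[
ABf=BCAf,\qquad\Pi_1Bf=\Pi_1T_2Af,\qquad\Pi_2f=\Pi_2CAf .
\]
\end{lemma}
\begin{proof}
We may assume that $\tau$ is regular and $Q\neq1$. Call a function \emph{tame} if it is holomorphic and $O(e^{-\delta|x|})$ on $|\im x|<\delta$, for some $\delta>0$ independent of $j$ near $1$. After shrinking $\delta$, tameness is preserved by the Fourier transform, $A$, $T_i^{\pm1}$ and $Z_i$. Below, to \emph{decay} means to decay exponentially in the $L^2$ sense, at a rate independent of $j$. Only finitely many operations occur, so we may assume that $\ell$ is much smaller than all these rates.

By (\ref{Ashift}) and Definition \ref{action}, for any pair $v=(v_1,v_2)$ we have
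\begin{equation}\label{formulas}
Av=(A(x-\sigma)v_1,\,Av_2-A^\natural v_1),\qquad Bv=(Bv_1+B^\natural Z_1v_2,\,Bv_2),
\end{equation}
whenever the right sides lie in $H_2\oplus H_1$. This applies to tame pairs. The first formula also applies to $v=Bf$. Indeed, $A^\natural$ is holomorphic on a fixed strip above the real line, so $v_1=B^\natural Z_1f_2$ and $Z_2v_1$ decay at $+\infty$. In these cases $h=A^\natural v_1$ decays at both ends, and $k(Av)=Ak(v)+(Q-1)h$.

By (\ref{coord}), (\ref{Deltau}) and (\ref{ku2}), the class of $v$ can be read from the two functions $(k(v),v_2)$. The result is unchanged if we subtract $((Q-1)h,(Z_2-1)h)$, as the Fourier transform of $h$ is holomorphic near $Y-\sigma$. In terms of these two functions, $B$ and $T_2$ act by multiplication, and $Av$ is represented by
\[
(Ak(v),\ Av_2-Z_2A^\natural v_1).
\]
Let $f^0=T_2Af=(T_2Z_1Af_2,\,T_2Af_2)$, which is tame. Then $ABf$ and $BCAf=BT_2^{-1}Af^0$ are represented by
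\[
(ABk(f),\ ABf_2-Z_2A^\natural B^\natural Z_1f_2)\quad\text{and}\quad(BCAk(f),\ BCAf_2-Z_2BC^\natural AZ_1f_2).
\]
These agree by Proposition \ref{basic} (iii) and Lemma \ref{shifted}. This proves the first identity.

We obtain the other two by taking residues in the first. If $u_1(v)$ continues meromorphically to $-\ell<\im x<0$, put
\[
\vartheta_1(v)=\big((Z_1-1)u_1(v)\big)(x_0)-v_1(x_0).
\]
Suppose that the Fourier transform of $u_2(v)$ decays at $+\infty$. Choosing a representative with $v_2$ Hermite, we see that both components are holomorphic on $-2\ell<\im x<0$. Since $Q\ne1$, this gives $\vartheta_1(v)=0$. Moreover, $\vartheta_1(v)=0$ implies
\[
\vartheta_1(T_1^{\pm1}v)=0\qquad\text{and}\qquad\vartheta_1(Av)=(A(x_0)-E_0)\,v_1(x_0),
\]
where $A(x_0)\ne E_0$. Now $BT_2^{-1}-1$ decays as $p\to+\infty$, and so
\[
\vartheta_1(ABf)=\vartheta_1(BT_2^{-1}Af^0)=\vartheta_1(Af^0).
\]
As $\vartheta_1(Bf)=\vartheta_1(f^0)=0$, we get $\Pi_1Bf=\Pi_1f^0$.

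Finally, let $\vartheta_2=\vartheta_1\circ\Delta$. By (\ref{Deltau}), it vanishes on $v$ if $u_1(v)$ decays at $-\infty$. This holds for $f$, for $Af^0$ and for $(A-1)Bf$. Hence $\vartheta_2(f)=\vartheta_2(CAf)=0$ and $\vartheta_2(Bf)=\vartheta_2(ABf)=\vartheta_2(BCAf)$, which gives $\Pi_2f=\Pi_2CAf$.
\end{proof}

\begin{theorem}\label{pentagon}
If $\det(\alpha,\beta)=1$, then for all $j>1$ we have
\[
\mu_\alpha\mu_\beta=\mu_\beta\mu_{\alpha+\beta}\mu_\alpha:\ \cE_{\{\alpha,\beta\}}\to\cE_{\{-\alpha,-\beta\}} .
\]
\end{theorem}
\begin{proof}
By Clifford symmetry we may take the seed $\{1,2\}$. By Lemmas \ref{bundle} and \ref{analytic} we may assume that $j$ is close to $1$.

Put $\mathsf D=(\mu_1\mu_2)^{-1}\mu_2\mu_{12}\mu_1$. Lemma \ref{narrow} says exactly that $\mathsf D$ fixes $(f,0,0)$ for the classes $f$ considered there. By continuity, it does so whenever $f_1|_Y=0$. Let $m_1,m_2$ be the slot coordinates, and let $\mathcal N$ be the space of functionals of the form $\lambda\circ(\mathsf D-1)$. We have shown that $\mathcal N$ lies in the span of $m_1$, $m_2$ and the evaluations $f_1(y)$, $y\in Y$.

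The map $\mathsf M=T_1T_2\mu_1$ is an automorphism of $\cE_{\{1,2\}}$, and (\ref{easy}) gives
\[
\mathsf M^5=(T_1T_2)^5\mu_{-12}\mu_{-1}\mu_2\mu_{12}\mu_1=(T_1T_2)^6\,\mathsf D=\Delta^4\mathsf D .
\]
Hence $\mathsf M$ commutes with $\mathsf D$, and $\mathcal N\circ\mathsf M^{-1}=\mathcal N$. Composition with $\mathsf M^{-1}$ carries the above span to the span of $m_1$, $m_2$ and evaluations of the Fourier transform of $f_2$. Intersecting the two spans, we find $\mathcal N\subseteq\C m_1+\C m_2$.

Now $m_1\circ\mathsf M^{-1}$ is nonzero on $\cE$, whereas $m_2\circ\mathsf M^{-1}$ is a nonzero multiple of $m_1$. So $\mathcal N\subseteq\C m_2$, and then $\mathcal N=0$.
\end{proof}

\begin{lemma}\label{normal}
Let $0\ne v_2\in L_2$ and $v_1=T_2T_1v_2\in L_1$. Then $T_{12}v_1=v_2$.
\end{lemma}
\begin{proof}
Apply Theorem \ref{pentagon} to $(0,v_1,0)$ and to $(0,0,v_2)$, and compare the components in the slot $L_{-1}$. We obtain
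\[
t(1-j)\Pi_1T_2v_1=-E_0v_1=t(1-j)\Pi_1v_2 .
\]
Since $T_{12}=T_1T_2T_1^{-1}$, it follows that $\Pi_1T_{12}v_1=\Pi_1v_2\neq0$. Both $T_{12}v_1$ and $v_2$ lie on the line $L_2$, so they are equal.
\end{proof}

\section{Volumes of cycles of operators}

In this section a \emph{space} is $H\oplus\C^S$ or $\C^S$, with $S$ a finite set and the standard inner product. We enlarge $\cS$ and $\cT$ by finitely many rows and columns of Schwartz functions. An \emph{arrow} is an invertible map of the form $M(g\oplus1)$, where $M\in\cT$ and $g$ is a word in $A,T_i,\chi_i$, or an invertible matrix.

A \emph{chain} is a $\Q$-linear combination of strings $[g_1|\cdots|g_n]$ of arrows, listed in the order in which they are applied. We identify strings that differ by relabelling the sets $S$, and we impose
\[
[g_1\oplus g_1'|\cdots|g_n\oplus g_n']=[g_1|\cdots|g_n]+[g_1'|\cdots|g_n']
\]
for finite matrices $g_i'$. The boundary $\partial$ is that of the nerve.

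\begin{definition}
For a string $[g_1|g_2|g_3]$ put $h_0=1$ and $h_i=(g_i\cdots g_1)^*(g_i\cdots g_1)\in\cT$. Let $h=\sum t_ih_i$ on the standard simplex $\triangle^3$, and let $\theta=h^{-1}dh$. We define
\[
\vol[g_1|g_2|g_3]=\frac1{12i}\int_{\triangle^3}\Tr\theta^3 .
\]
\end{definition}

The coefficients of $\theta^2$ are commutators, so $\theta^3$ is of trace class. The form $\Tr\theta^3$ is closed, because $\Tr(\theta\cdot\theta^3)=-\Tr(\theta^3\cdot\theta)$. It is also invariant under $h\mapsto g^*hg$. Hence $\vol$ is a cocycle. It is additive in direct sums and vanishes on strings of diagonal matrices.

\begin{lemma}\label{finite}
If $z$ is a $3$-cycle on finite-dimensional spaces, then $\vol(z)\in\cR$.
\end{lemma}
\begin{proof}
Strings of matrices, up to relabelling, form a simplicial free commutative monoid $\mathcal M$ under direct sum. Our chain complex is $\mathcal M^{\mathrm{gp}}\otimes\Q$. Since the relabelling groups are finite, $\mathcal M$ has the rational homology of $\coprod_nB\mathrm{GL}_n(\C)$, with $\C$ discrete. By the group completion theorem \cite[Appendix Q]{FM}, $\mathcal M^{\mathrm{gp}}$ has that of $\Z\times B\mathrm{GL}(\C)$. The Hurewicz map of a simplicial abelian group is split by the map which adds up simplices. So $z$ is homologous to an ordinary cycle of some $\mathrm{GL}_n(\C)$.

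By \cite{Suslin}, $H_3(\mathrm{GL}_n(\C),\Q)$ is spanned by the classes coming from $\mathrm{SL}_2(\C)$ and from the diagonal torus. For $\mathrm{SL}_2(\C)$, the simplex $h$ projects onto a geodesic simplex of hyperbolic space, and $\Tr\theta^3/12i$ is the volume form. Now apply Proposition \ref{rigid}.
\end{proof}

Fix a linear extension $\Tr'$ of the trace from $\cS$ to $\cT$, and for an arrow $g$ put
\[
\nu_g(M)=\Tr'(gMg^{-1}-M),\qquad L(g)=\log(g^*g).
\]
Note that $\nu_g(M)$ depends only on $g$ and $M$ modulo $\cS$.

\begin{lemma}\label{variation}
For a smooth one-parameter family of strings, with $\Xi=\dot g_1g_1^{-1}\in\cT$, the derivative of $\vol[g_1|g_2|g_3]$ is
\[
\mathsf b(\partial[g_1|g_2|g_3])+\mathsf l\pm\tfrac12\im\nu_{g_2}\big(\Xi\,g_2^{-1}L(g_3)g_2\big).
\]
Here $\mathsf b$ is a $2$-cochain on families, additive in direct sums, and the sign is universal. The term $\mathsf l$ depends only on the symbols of $g_2^*g_2$, $(g_3g_2)^*(g_3g_2)$ and $\Xi+\Xi^*$, and it is linear in the last of these.
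\end{lemma}
\begin{proof}
The form $\Tr\theta^3$ is closed on the product of $\triangle^3$ with the parameter interval. By Stokes' theorem, the derivative is an alternating sum of integrals over the four faces. These make up a coboundary, except that the face opposite to the vertex $0$ carries $g_1^*hg_1$ instead of the function $h$ attached to $[g_2|g_3]$. After conjugation by $g_1$, this amounts to adding $M=\Xi+h^{-1}\Xi^*h$ to $h^{-1}\dot h$.

Write $\theta=\theta_1dt_1+\theta_2dt_2$ on that face. The extra term is $\pm1/12i$ times the integral of
\[
\Tr\big(M[\theta_1,\theta_2]+\theta_1[\theta_2,M]+\theta_2[M,\theta_1]\big)=3\Tr(M[\theta_1,\theta_2])+\Tr[M\theta_2,\theta_1]-\Tr[M\theta_1,\theta_2].
\]
The trace of a commutator depends only on symbols, so the last two terms give $\mathsf l$. Since $\theta_i^*=h\theta_ih^{-1}$, the first term is $6i\im\Tr(\Xi[\theta_1,\theta_2])$. Next, $\theta^2=-d\theta$, and
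\[
\oint\theta=L(g_2)+g_2^{-1}L(g_3)g_2-L(g_3g_2).
\]
With $\mathsf b'[g_1|g_2]=\Tr'(\dot g_1g_1^{-1}L(g_2))$, a direct expansion gives
\[
\Tr\Big(\Xi\oint\theta\Big)+\mathsf b'(\partial[g_1|g_2|g_3])=-\nu_{g_2}\big(\Xi\,g_2^{-1}L(g_3)g_2\big).\qedhere
\]
\end{proof}

\section{Construction of a cycle from the associahedron}

Let $\tau$ range over a compact interval, and identify $\cE$ with $H$ by Proposition \ref{symbol}. Choose smooth bases $v_\beta=v_{-\beta}$ of the lines $L_\beta$ which translations permute up to roots of unity, and such that
\[
v_{12}=T_1v_2,\qquad v_1=T_2v_{12},\qquad v_{123}=T_1v_{23}.
\]
Mutations are now families of arrows. We record with each arrow the corresponding operator on $H$, which for $\mu_\alpha$ is $A_\alpha$. All relations used below also hold on $H$.

Let $E$ and $E'$ be the eigenvalues of $A_1$ on $L_3$ and of $A_3$ on $L_1$. A Clifford element carries the pair $(A_{-1},L_3)$ to $(A_3,L_1)$. So (\ref{inversion}) and Lemma \ref{normal} give, up to roots of unity,
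\begin{equation}\label{scalars}
EE'=t,\qquad T_{23}v_3=v_2,\qquad T_{123}v_3=T_1T_{23}T_1^{-1}v_3=t^{-1}v_{12}.
\end{equation}

We recall three standard facts about chains.
\begin{itemize}
\item For commuting $g,g'$, the cycle $g\wedge g'=[g|g']-[g'|g]$ is bilinear up to boundaries of chains in the same abelian group. In particular, it is a boundary if $g$ has finite order.
\item The \emph{area} of a string $[\lambda|\lambda']$ of scalar functions is $\frac12\lambda\wedge\lambda'$, in the rational exterior square of the group of nonvanishing smooth functions of $\tau$. A $2$-cycle of scalars with area zero is a boundary.
\item Conjugation $g\mapsto\bar g=\rho g\rho^{-1}$ is homotopic to the identity. The homotopy sends $[g|g']$ to the \emph{prism} $[\rho|\bar g|\bar g']-[g|\rho|\bar g']+[g|g'|\rho]$.
\end{itemize}

Let $R'$ be the product of $R$ and a translation that sends the roots $12$, $23$ to $-23$, $-12$.

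\begin{proposition}\label{cycle}
There is a smooth family $\hat z$ of $3$-cycles which is a sum of the following:
\begin{enumerate}
\item[\textup{(a)}] strings of words in translations and mutations at $1,2,3,12,23,123$;
\item[\textup{(b)}] strings of words in translations, $T_{12}$, $T_{23}$ and mutations at $\pm12,\pm23$;
\item[\textup{(c)}] strings of scalars;
\item[\textup{(d)}] $\pm\frac12$ times the prism of $R'$ over $\mu_{12}\wedge\mu_{23}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Consider the following paths of mutations from $\{1,2,3\}$ to $\{-1,-2,-3\}$, each written in the order of application:
\begin{gather*}
(2,3,1)\to(3,23,2,1)\to(3,23,1,12,2)\to(3,1,123,23,12,2)\to(1,3,123,23,12,2)\\
\to(1,3,123,12,23,2)\to(1,12,3,23,2)\to(1,12,2,3)\to(2,1,3)\to(2,3,1).
\end{gather*}
The nine moves are the six pentagons and three squares of the associahedron. Each move involves $\cE$ and two slots, where it is an identity by Theorem \ref{pentagon} or (\ref{easy}).

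It is also an identity on the third slot. This is clear for the first move and for the squares. For the second move it says that $T_2A_{12}=A_1T_2$. For the third it says that
\[
A_{23}T_{123}A_1=T_{123}A_{-1}A_1=T_{123}T_1=T_1T_{23}\qquad\text{on }L_3 .
\]
Moves 6, 7 and 8 are the reverses of moves 3, 2 and 1, with the indices $1$ and $3$ exchanged.

To a path $(g_1,\dots,g_n)$ attach the chain $\sum_{i<n}[g_i\cdots g_1|g_{i+1}]$. To a move attach the chain of the new subpath minus that of the old one. The sum over the nine moves is a $2$-cycle. All paths between two vertices have the same composite, so this cycle bounds its cone, which is of type (a).

We now bound the same cycle in a second way. Split off the third slot of each move, and write $\mathsf P(\alpha,\beta)$ for the chain of the pentagon on $\cE_{\{\alpha,\beta\}}$. The remaining parts of moves 1 and 7, of moves 2 and 8, and of moves 4 and 9 cancel. The cycle becomes
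\begin{equation}\label{boundary}
\mathsf P(1,23)-\mathsf P(3,12)+\mu_{12}\wedge\mu_{23}+(\text{third slots}).
\end{equation}
By (\ref{scalars}), the scalars on the third slot are, up to roots of unity, as follows.
\[
\begin{array}{c|c|c|c|c}
\text{move}&\text{slot}&\text{old subpath}&\text{new subpath}&\text{area}\\\hline
1&1&(1,E')&(E',1,1)&0\\
2&-23&(1,E)&(1,E,1)&0\\
3&-3&(1,1)&(E,t^{-1},E')&-\frac12E\wedge E'
\end{array}
\]
In each square the two subpaths carry the same scalars up to roots of unity, so the area is zero. Reversing a move and exchanging $E$ with $E'$ preserves the areas in the table. Thus the total area of the third slots is $-E\wedge E'$.

The translation $\chi_2\chi_1^2$ sends $1,23,123$ to $3,12,123$. Up to scalars, the boundary of $\mathsf P(1,23)$ is $[\mu_{123}]$. So the prism of this translation shows that $\mathsf P(1,23)-\mathsf P(3,12)$ is homologous to a sum of cycles $g\wedge g'$ with $g$ of finite order. It therefore bounds a chain of types (a) and (c).

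Finally, on $\cE_{\{12,23\}}$ the prism of $R'$ and (\ref{easy}) give
\[
\mu_{12}\wedge\mu_{23}\sim\mu_{-23}\wedge\mu_{-12}=(T_{23}\mu_{23}^{-1})\wedge(T_{12}\mu_{12}^{-1}).
\]
Since $T_{23}T_{12}^{-1}$ has finite order, bilinearity yields
\[
2\,\mu_{12}\wedge\mu_{23}\sim\mu_{12}\wedge T_{12}-\mu_{23}\wedge T_{23}.
\]
Split off the slot $23$ from the first term on the right, and the slot $12$ from the second. The parts that remain are conjugate under a translation, so their difference bounds a prism of type (b). The two slots contribute the area $E\wedge t-E'\wedge t=2E\wedge E'$.

Hence (\ref{boundary}) is homologous to a cycle of scalars of area $-E\wedge E'+E\wedge E'=0$, and this bounds a chain of type (c). The difference of the two bounding chains is $\hat z$.
\end{proof}

Put $A_\omega(x)=A(x+\omega)$ and
\[
J(\tau)=\int_\A\big(\log|A|\,d\arg A_\omega-\log|A_\omega|\,d\arg A\big).
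\]
The integral converges because $\log|A|$ decays exponentially at both ends.

\begin{theorem}\label{difference}
Suppose that $j>1$ and $Q=1$ at both $\tau_0$ and $\tau_1$. Then
\[
\int_{\tau_0}^{\tau_1}(1-j^{-2})J(\tau)\,d\tau\in\cR .
\]
\end{theorem}
\begin{proof}
Let $z$ be the cycle on $H$ obtained from $\hat z$ by discarding the scalars and replacing each arrow by the corresponding operator on $H$. Put $\mathsf v(\tau)=\vol(\hat z)-\vol(z)$.

First, let $Q=1$. By Lemma \ref{RM}, the arrows of $\hat z$ preserve the sum of the slots and $\ker k$, and they induce the arrows of $z$ on the quotient. So they are block triangular. Scale their off-diagonal blocks to zero. Along this family $\Xi$ lies in $\cS$, so the volume is constant by Lemma \ref{variation}. We arrive at the sum of a finite-dimensional cycle and, up to a unitary equivalence, a conjugate of $z$ by an element of $\cT$. By Lemma \ref{finite}, $\mathsf v(\tau_0)$ and $\mathsf v(\tau_1)$ lie in $\cR$.

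Second, we differentiate $\mathsf v$ by Lemma \ref{variation}. The terms $\mathsf b$ vanish on cycles. The terms $\mathsf l$ agree for $\hat z$ and $z$, because the symbols of the $\kappa(g)$ have modulus one. On strings of type (a), the remaining terms agree by Proposition \ref{symbol} (i).

On strings of types (b) and (d), the symbol of $L(g_3)$ is supported on the two edges of Proposition \ref{symbol} (ii), and the symbol of each $\kappa(g)$ is constant on each of them. If $M$ is supported on an edge where the symbol of $\kappa$ is a constant $\kappa_0$, then
\[
\Tr(\kappa M\kappa^{-1}-M)=\Tr[\kappa-\kappa_0,\,M\kappa^{-1}]=0,
\]
as both products are of trace class. Thus the factor $\kappa(g_2)$ does not affect $\nu_{g_2}$. The only difference between $\hat z$ and $z$ is the summand $\dot\kappa(g_1)\kappa(g_1)^{-1}$ of $\Xi$.

On the two edges this summand vanishes unless $g_1=R'$. For $g_1=R'$ it is $0$ on one edge and $\pm\dot Q/Q=\pm2\pi i(1-j^{-2})$ on the other. So only
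\[
\pm\tfrac12\big([R'|\mu_{-23}|\mu_{-12}]-[R'|\mu_{-12}|\mu_{-23}]\big)
\]
contributes. After conjugation by a Clifford element, Lemma \ref{calculus} (iii) gives
\[
\mathsf v'(\tau)=\pm\tfrac12(1-j^{-2})J(\tau),
\]
with a constant sign. The theorem follows by integration.
\end{proof}

\section{Partial zeta values as regulators}

It remains to express the integral of Theorem \ref{difference} by zeta values. Evaluating an Eisenstein cocycle at a real quadratic fixed point is a familiar device; compare \cite{Kopp} and \cite{VZ}. Put $\mathsf s(z)=2-z-z^{-1}$, and for $\im\tau>0$ define
\[
F(\tau)=\sum_{n\ge1}\frac{\zeta^n-\zeta^{-n}}{n^2\,\mathsf s(q^n)}=\frac1{4\pi^2}\sum_{n\neq0}\sum_{m\in\Z}\frac{\sgn(n)\,\zeta^n}{n^2(n\tau+m)^2},\qquad G(\tau)=\int_{i\infty}^\tau F(z)\,dz,
\]
and
\begin{equation}\label{Psi}
\Psi(\tau)=(j-j^{-1})\big(F(\gamma\tau)-F(\tau)\big)-2c\big(G(\gamma\tau)-G(\tau)\big).
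\end{equation}

\begin{lemma}\label{primitive}
The function $\Psi$ continues holomorphically across the half-line $j>1$, and on it
\[
\im\Psi'=2(1-j^{-2})J .
\]
\end{lemma}
\begin{proof}
Let $I=\int_\A\log A(x)\,d\log\big(A(x+\omega)/A(x-\omega)\big)$. Integration by parts and translation by $\omega$ give $\im I=2J$. By (\ref{logA}) and Parseval's formula,
\[
I=-\frac{2\pi i}c\int_\A\frac{\pr\omega y-\pr\omega y^{-1}}{y_\infty\,\mathsf s(\pr y\eta)\,\mathsf s(\pr y\te)}\,dy .
\]
This is holomorphic for $j\notin(-\infty,0]$. For $\im\tau>0$, close the contours in the lower half-plane. There are double poles at $y=n\eta$ and $y=n\te$ for $n\geq1$. The residue at $n\eta$ is
\[
\frac c{4\pi^2}\Big(j\frac d{d\tau}-c\Big)\frac{\zeta^n-\zeta^{-n}}{n^2\,\mathsf s(q^n)},
\]
and that at $n\te$ is obtained by replacing $\tau$ and $j$ with $\gamma\tau$ and $-1/j$. Hence
\[
I=cF(\tau)-jF'(\tau)+cF(\gamma\tau)+j^{-1}F'(\gamma\tau).
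\]
Differentiating (\ref{Psi}), we find $\Psi'=(1-j^{-2})I$.
\end{proof}

Suppose now that $\operatorname{tr}\gamma>2$. Let $\tau_\gamma$ be the fixed point of $\gamma$ with $\epsilon=c\tau_\gamma+d>1$. The unit $\epsilon$ preserves the lattice $\Lambda=\Z\tau_\gamma+\Z$ and its character $\psi(n\tau_\gamma+m)=\zeta^n$. Sums over $\Lambda/\epsilon$ run over the orbits of $\epsilon^\Z$ on $\Lambda\setminus\{0\}$.

\begin{lemma}\label{value}
We have
\[
\Psi(\tau_\gamma)=-\frac{(\epsilon-\epsilon^{-1})(\tau_\gamma-\tau_\gamma')^2}{4\pi^2}\sum_{\lambda\in\Lambda/\epsilon}\frac{\sgn(\lambda')\,\psi(\lambda)}{(\lambda\lambda')^2}.
\]
\end{lemma}
\begin{proof}
The points $z_l=\gamma^l(i)$ tend to $\tau_\gamma$ nontangentially, and $\delta_l=z_l-\tau_\gamma$ has size $\asymp\epsilon^{-2l}$. The term of $4\pi^2F(z_l)$ indexed by $\lambda=n\tau_\gamma+m$ is
\[
\frac{\sgn(n)\psi(\lambda)}{(n\lambda+n^2\delta_l)^2}\ll\min\big((n\lambda)^{-2},\,n^{-4}|\delta_l|^{-2}\big).
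\]
The terms with $|\lambda|\ge1$ contribute $O(1)$.

If $|\lambda|<1$, then $|\lambda'|\ll|n|$. Along the part of an orbit where $|\lambda|<1$, the numbers $|\lambda'|$ grow geometrically from a value bounded below. So this part contributes $O(l(\lambda\lambda')^{-2})$, uniformly in the orbit. As $\lambda\to0$ in a fixed orbit, $\sgn(n)=-\sgn(\lambda')$ and $n\lambda\to-\lambda\lambda'/(\tau_\gamma-\tau_\gamma')$, and there are $l+O(1)$ terms with $n^2|\delta_l|<1$. By dominated convergence,
\[
\lim_{l\to\infty}\frac{F(z_l)}l=-\frac{(\tau_\gamma-\tau_\gamma')^2}{4\pi^2}\sum_{\lambda\in\Lambda/\epsilon}\frac{\sgn(\lambda')\psi(\lambda)}{(\lambda\lambda')^2}.
\]
The same bound on the segment from $z_l$ to $z_{l+1}$ shows that $G(z_{l+1})-G(z_l)\to0$. Hence $F(z_{l+1})-F(z_l)$ tends to $\Psi(\tau_\gamma)/(\epsilon-\epsilon^{-1})$ by (\ref{Psi}). Comparing the two limits gives the formula.
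\end{proof}

\begin{theorem}\label{lattice}
Let $\Lambda$ be a lattice in a real quadratic field $K$, and let $\psi$ be a character of $\Lambda$ of finite order. Let $\epsilon>1$ be a totally positive unit preserving $\Lambda$ and $\psi$. Then
\[
\frac{\sqrt{d_K}}{i\pi^2}\sum_{\lambda\in\Lambda/\epsilon}\frac{\sgn(\lambda')\,\psi(\lambda)}{(\lambda\lambda')^2}\in\cR .
\]
\end{theorem}
\begin{proof}
The sum is purely imaginary, and it vanishes if $\psi$ is trivial. Scaling $\Lambda$, or replacing $\epsilon$ by a power, multiplies it by a nonzero rational number. The kernel of $\psi$ contains a primitive vector, which we scale to $1$. So we may assume that $(\Lambda,\psi,\epsilon)$ arises from some $N$, $\zeta$ and $\gamma$ as above. Since $\epsilon-\epsilon^{-1}=c(\tau_\gamma-\tau_\gamma')\in\sqrt{d_K}\,\Q$, by Lemma \ref{value} we must show that
\[
\Omega(\gamma)=\im\Psi(\tau_\gamma)
\]
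lies in $\cR$. We keep $N$ and $\zeta$ fixed and vary $\gamma$.

Let $U=\left[\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right]$. The matrices $\gamma$ and $U\gamma$ define the same function $\Psi$, and $Q=1$ at both $\tau_\gamma$ and $\tau_{U\gamma}$. Theorem \ref{difference} and Lemma \ref{primitive} therefore give
\begin{equation}\label{move}
\Omega(U\gamma)\equiv\Omega(\gamma)\pmod\cR .
\end{equation}
Conjugation by $U$ does not change $\Omega$. So, after multiplying $\gamma$ on both sides by powers of $U$, we may assume that its entries are positive.

By Lemma \ref{value}, we have $\Omega(\gamma^2)=2\operatorname{tr}(\gamma)\Omega(\gamma)$. The same lemma shows that $\Omega(\gamma U\gamma)=\Omega(U\gamma^2)$. Indeed, these two matrices are conjugate by $\gamma\in\Gamma_1(N)$, so their lattices and characters differ by the factor $c\tau_{U\gamma^2}+d$. This factor is positive, and its norm is positive because both matrices have a positive lower left entry.

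Using (\ref{move}) three times, we obtain modulo $\cR$
\begin{align*}
2\operatorname{tr}(\gamma)\,\Omega(\gamma)&=\Omega(\gamma^2)\equiv\Omega(U\gamma^2)=\Omega(\gamma U\gamma)\equiv\Omega\big((U\gamma)^2\big)\\
&=2(\operatorname{tr}(\gamma)+c)\,\Omega(U\gamma)\equiv2(\operatorname{tr}(\gamma)+c)\,\Omega(\gamma).
\end{align*}
Thus $2c\,\Omega(\gamma)\in\cR$. Since $\cR$ is a $\Q$-vector space, $\Omega(\gamma)\in\cR$.
\end{proof}

\begin{theorem}\label{main}
Let $K$ be a real quadratic field and $\mathfrak m$ a nonzero ideal of its ring of integers. For every $\fC\in\mathrm{Cl}(\mathfrak m\infty_2)$ there is an element $\xi_\fC\in\mathcal B(\overline\Q)$ such that
\[
\zeta'(-1,\fC)-\zeta'(-1,\mathfrak r\fC)=\frac1\pi D(\xi_\fC).
\]
In particular, every character $\chi$ of $\mathrm{Cl}(\mathfrak m\infty_2)$ with $\chi(\mathfrak r)=-1$ satisfies
\[
L'(-1,\chi)=\frac1{2\pi}\sum_\fC\chi(\fC)D(\xi_\fC).
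\]
\end{theorem}
\begin{proof}
Take an integral ideal $\mathfrak b\in\fC^{-1}$ and an element $x\in\mathfrak b$ with $x\equiv1\pmod{\mathfrak m}$. Let $\epsilon>1$ be a totally positive unit congruent to $1$ modulo $\mathfrak m$. Then $Z(s,\fC)$ is a rational multiple of $\mathrm N(\mathfrak b)^sZ_0(s)$, where
\[
Z_0(s)=\sum_{\lambda\in(x+\mathfrak{bm})/\epsilon}\frac{\sgn(\lambda')}{|\lambda\lambda'|^s}.
\]
Let $\Lambda$ be the dual of $\mathfrak{bm}$ under the trace form. Hecke's functional equation (\cite[Chapter VII, \S\S7--8]{Neukirch}) reads
\[
\frac{\Gamma(s)}{(2\pi)^s}Z_0(s)=\frac{\pm i}{\mathrm N(\mathfrak{bm})\sqrt{d_K}}\,\frac{\Gamma(1-s)}{(2\pi)^{1-s}}\sum_{\lambda\in\Lambda/\epsilon}\frac{\sgn(\lambda')\,e(x\lambda+x'\lambda')}{|\lambda\lambda'|^{1-s}} .
\]
Letting $s\to-1$, we see that $Z_0(-1)=0$, and that $\pi Z_0'(-1)$ is a rational multiple of the number in Theorem \ref{lattice}.
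\end{proof}

\begin{remark}
The characters in Theorem \ref{main} are those attached to the newforms $f$ of weight one with real multiplication. So $\pi L'(f,-1)$ is a period in the sense of Kontsevich and Zagier for every such $f$.
\end{remark}

\begin{example}
Let $K=\Q(\sqrt5)$, and let $\mathfrak m$ be the prime above $29$ modulo which $(1+\sqrt5)/2\equiv6$. Then $\mathrm{Cl}(\mathfrak m\infty_2)\simeq\mathbb F_{29}^*/\langle-6\rangle$ is cyclic of order $4$, and $\mathfrak r$ is its element of order $2$. Let $\chi$ be a character of order $4$. The quotient of $\chi$ by its conjugate under $\mathrm{Gal}(K/\Q)$ also has order $4$, so the associated newform of level $145$ has no complex multiplication. Borel's theorem describes only $|L'(-1,\chi)|^2$. Theorem \ref{main} shows that the real and imaginary parts of $\pi L'(-1,\chi)$ both lie in $\cR$.
\end{example}

\end{document}
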